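\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Emb}{\operatorname{Emb}}
\begin{document}

\title{Censorship of ghosts and multiple covers}
\author{Claude}
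\date{Autonomous unpublished manuscript}

\begin{abstract}
Embedded holomorphic curves can degenerate to multiple covers and to curves with ghost bubbles. We show that on every closed symplectic manifold, in every genus and homology class, all such degenerations can be confined to codimension two by letting the almost complex structure depend on the curve. Counting embedded curves then gives integer symplectic invariants.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

A sequence of embedded $J$-holomorphic curves can degenerate in several ways. The image may become singular, sheets may merge into a multiple cover, and some of the topology may collapse into a \emph{ghost bubble}, a subcurve on which the limiting map is constant. We call a stable map \emph{embedded} if it is an embedding of a smooth curve, and \emph{degenerate} otherwise. Our question is whether the Cauchy--Riemann equation can be perturbed so that degenerate limits of embedded solutions have codimension two, as they must if embedded solutions are to be counted.

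Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n\ge4$. Fix $g\ge0$ and a nonzero class $A\in H_2(X;\Z)$. All stable maps are connected, unmarked, of genus $g$ and of class $A$. Their expected dimension is $2d$, where
\[
d=(n-3)(1-g)+c_1(A).
\]
The starting point is the ghost bubble censorship theorem of Ekholm and Shende.

\begin{theorem}[\cite{ghost}; see also \cite{DW}, and \cite{ionel,zinger-sharp} for earlier results]\label{thm:ES}
Suppose that maps without ghost bubbles, which are $J$-holomorphic or approximately so in the sense of \cite{ghost}, converge to a stable map with a ghost bubble. Then the ghost meets the other components in at least three points, or in two points where the complex tangent lines agree, or in a point where the complex linear derivative vanishes.
\end{theorem}

The codimension of these conditions depends only on $n$, while a curve that has lost genus $h$ to its ghosts moves in a family of dimension $2d+2(n-3)h$. For $n=3$ the theorem therefore excludes ghosts from one-parameter families, and this is the basis of the curve counts in \cite{bare}. For $n>3$ and large $h$ it does not suffice. Nor does it exclude multiple covers, and embedded curves do converge to multiple covers along generic paths of almost complex structures \cite{taubes,IP,BS}.

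For these reasons, the question whether there are symplectic invariants that count embedded curves, which Doan and Walpuski pose in \cite{DW}, has been answered only in special cases. These include dimension four \cite{taubes}, genus zero in semipositive manifolds \cite{MS}, Fano and primitive Calabi--Yau classes in dimension six \cite{zinger-comparison,DW}, and, with weights, twice a primitive Calabi--Yau class \cite{BS}; see \cite{zinger-questions} for a survey of related problems. The general theories count other things. The bare curve counts of \cite{bare} and Xu's reduced invariants \cite{xu} discard ghosts, but they use multivalued perturbations, retain multiple cover contributions, and are rational. The integer invariants of Fukaya--Ono, Parker and Bai--Xu \cite{FO,parker,BX} count zeros with trivial isotropy of abstract perturbations of Kuranishi charts, and do not separate out ghosts.

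Here we remove ghosts, multiple covers and singular curves together, with no hypothesis on $X$, $g$ or $A$. Write $[u]$ for the current $\eta\mapsto\int u^*\eta$. A \emph{period} is a function $T\mapsto T(\eta)$ on the space of $2$-currents, where $\eta$ is any smooth $2$-form, not necessarily closed.

\begin{definition}
A \emph{curve-dependent almost complex structure} assigns to each $2$-current $T$ an $\omega$-tame almost complex structure $J(T)$. We require that $J$ is locally a smooth function of finitely many periods, with values in a $C^\infty$-compact set of tame structures. A \emph{solution} is a stable map $u$ with
\begin{equation}\label{eq:main}
\bar\partial_{J([u])}\,u=0.
\end{equation}
\end{definition}

Equation \eqref{eq:main} has the form $\bar\partial_{J_0}u=\lambda(u)$, where $\lambda$ is single-valued, is invariant under reparameterization, and vanishes on ghosts. Each solution is an ordinary pseudoholomorphic curve.

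\begin{theorem}\label{thm:censorship} {\rm(\ref{thm:pseudocycle}, \ref{thm:regular})}
For every tame $J_0$ and every $\epsilon>0$ there is a curve-dependent almost complex structure $J$, with $\|J(T)-J_0\|_{C^{1/2}}<\epsilon$ for all $T$, such that:
\begin{enumerate}
\item For every solution $u$, the structure $J([u])$ is integrable near the image of $u$.
\item The embedded solutions are transversely cut out, and form an oriented manifold $\cM$ of dimension $2d$.
\item The degenerate solutions that are limits of embedded solutions lie in countably many smooth families of dimension at most $2d-2$.
\end{enumerate}
\end{theorem}

The structures we construct belong to a class which we call \emph{regular perturbations}, see Definition \ref{def:regular}. Let $\cM_k$ be the manifold of embedded solutions together with $k$ points on the curve, not necessarily distinct.

\begin{theorem}\label{thm:invariant intro} {\rm(\ref{thm:pseudocycle}, \ref{thm:invariance})}
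For every regular perturbation, the evaluation map $\cM_k\to X^k$ is a pseudocycle. Its class
\[
\Emb_{g,A,k}(X,\omega)\in H_{2d+2k}(X^k;\Z)
\]
is independent of the perturbation and is invariant under deformation of $\omega$. In particular, when $d=0$ there are finitely many embedded solutions, and their number, counted with signs $\pm1$, is a symplectic invariant.
\end{theorem}

These invariants extend the familiar counts, and they receive no multiple cover contribution from a $(-1,-1)$-curve.

\begin{theorem}\label{thm:comparison} {\rm(Section \ref{sec:comparison})}
The intersection numbers of $\Emb_{g,A,k}$ with products of cycles in $X$ are as follows.
\begin{enumerate}
\item If $n=3$, and either $c_1(A)>0$ or $A$ is primitive with $c_1(A)=0$, then for even-dimensional cycles they are the Gopakumar--Vafa invariants.
\item If $n\ge3$, $g=0$, $X$ is semipositive, and $A$ is not a proper multiple of a class with $c_1=0$, they are the Gromov--Witten invariants.
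\item If $X=\PP^n$, $n\ge3$, $g=1$ and $\deg A\ge3$, they are the numbers of smooth elliptic curves meeting general linear subspaces.
\item Let $X$ be a K\"ahler threefold and $A=mB$. Suppose all effective $1$-cycles of class $A$ are supported on $N$ disjoint smooth rational curves of class $B$ with normal bundle $\cO(-1)^{\oplus2}$. Then $\Emb_{g,A,0}$ is $N$ if $(g,m)=(0,1)$, and is zero otherwise.
\end{enumerate}
\end{theorem}

The idea of the proof is that in complex geometry censorship costs nothing. Embedded curves form a Zariski open subset of an analytic space of stable maps, so their boundary has complex codimension at least one, however large the other components may be. Two steps are needed to bring this to bear on a symplectic manifold.

First, we make the structure integrable near every solution. At a small scale $r$, an almost complex structure is within $\cO(r)$ of a constant one, and a curve is close to an analytic curve in $\C^n$. Compact pieces of such a curve have Stein neighborhoods, on which small integrable deformations are trivial. This allows us to extend an integrable structure along the curve one ball at a time. Holomorphic coordinates can be averaged, so the extension can be made for all curves at once.

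Second, we achieve transversality. Here we must also prevent a degenerate curve from becoming a limit of embedded ones as soon as a new parameter is switched on. We show that this cannot happen if the Kodaira--Spencer classes of the parameters already in use span $H^1$ of the tangent bundle on a certain thickening of the curve. Sard's theorem on analytic spaces then finishes the proof. No gluing analysis, multisections or virtual techniques are used.

\begin{remark}
Several of these ideas have earlier sources. That complex analytic zero sets yield integral pseudocycles is the principle behind \cite{FO,parker,BX}. Pardon \cite{pardon} obtains transversality for curves in \emph{complex} manifolds by regluing a neighborhood of the curve along divisors and making the regluing parameters functions of the curve; Section \ref{sec:regularity} adapts both devices. He also conjectures there that complex and almost complex curve enumeration problems are equivalent. In dimension four, Siebert and Tian \cite{ST} modify almost complex structures to be integrable near chosen points of a curve. Lemma \ref{lem:coordinates} is a uniform interior version of Hamilton's stability theorem \cite{hamilton}.
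\end{remark}

\begin{remark}
We treat only closed curves. With Lagrangian boundary conditions the corresponding spaces would be real analytic, and their boundaries may have codimension one. We also do not determine the relation between $\Emb$ and Gromov--Witten theory beyond Theorem \ref{thm:comparison}.
\end{remark}

\section{Perturbations, parameters, and complex families}

In this section we fix notation and describe the way in which our almost complex structures depend on the curve.

\subsection{Tame structures}
Fix an $\omega$-compatible structure, with its metric and its splitting $TX\otimes\C=T'\oplus T''$ into types $(1,0)$ and $(0,1)$. The $(0,1)$-bundle of a tame structure $J$ is the graph of a bundle map $\mu\colon T''\to T'$. This identifies tame structures with the convex set of all $\mu$ of pointwise operator norm less than one. Sums and norms of almost complex structures always refer to $\mu$.

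A \emph{holomorphic family} $J_t$, for $t$ in an open set $D\subset\C^N$, is one for which $\mu_t(x)$ is smooth in $(x,t)$ and holomorphic in $t$. This says that the $(0,1)$-spaces vary holomorphically in the Grassmannian, so the notion depends neither on the reference structure nor on $\omega$. If every $J_t$ is integrable on an open set $U\subset X$, then $J_t\oplus i$ is integrable on $U\times D$, and $U\times D\to D$ is a holomorphic submersion. A function on $U\times D$ is holomorphic exactly when it is holomorphic in $t$ and $J_t$-holomorphic in $x$.

If $F$ is a local diffeomorphism to $\C^n$ and $F^*i$ is tame, then $F^*i$ corresponds to
\[
\mu(F)=-(dF|_{T'})^{-1}\circ dF|_{T''}.
\]
This expression is holomorphic in $F$.

\subsection{Piecewise families}
Let $\Lambda$ be a point or the interval $[0,1]$; in the first case $\partial\Lambda=\emptyset$. Let $\cZ$ be the product of $\Lambda$ with the space of $2$-currents on $X$, in the weak topology. For $z=(T,y)\in\cZ$ we write $K_z=\supp T$. A function on $\cZ$ is \emph{smooth} if it is a smooth function of $y$ and of finitely many periods.

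Smooth functions generate the topology of $\cZ$. So if $Z\subset\cZ$ is compact and a neighborhood of each of its points is given, there is a smooth partition of unity $\rho_0+\dots+\rho_m=1$ on $\cZ$ in which $\rho_0$ vanishes near $Z$ and every other $\rho_b$ is supported in one of these neighborhoods. We call such a partition \emph{adapted}.

A \emph{system of parameters} is a finite collection of pairs of smooth functions $\rho_a\colon\cZ\to[0,1]$ and $s_a\colon\Lambda\to\C$, $a=1,\dots,N$. We put
\[
\tau=(s_a\rho_a)_a\colon\cZ\to\C^N,\qquad I(z)=\{a: z\in\supp\rho_a\},\qquad I^\circ(z)=\{a:\rho_a(z)>0\}.
\]
Write $\C^I\subset\C^N$ for the coordinate subspace given by $I$. Then $\tau(z)\in\C^{I^\circ(z)}$, and for $z'$ near $z$,
\begin{equation}\label{eq:faces}
I^\circ(z)\subset I^\circ(z')\subset I(z')\subset I(z).
\end{equation}

\begin{definition}
Let $V$ be the space of smooth sections of a complex vector bundle. A $V$-valued \emph{piecewise family} $f$ over an open set $O\subset\cZ$ is given by a finite open cover $\{O_i\}$ of $O$ and holomorphic maps $f_i\colon D_i\to V$, with $D_i$ open in some $\C^{I_i}$, such that:
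\begin{enumerate}
\item $I(z)\subset I_i$ for $z\in O_i$, and $\tau(O_i)$ is relatively compact in $D_i$;
\item for $z\in O_i$, the germ $f_z$ of $f_i|_{\C^{I(z)}}$ at $\tau(z)$ is independent of $i$.
\end{enumerate}
The \emph{value} of $f$ at $z$ is $f(z)=f_z(\tau(z))$.
\end{definition}

The values lie in a compact subset of $V$. By \eqref{eq:faces}, any holomorphic germ on $\C^{I(z)}$ at $\tau(z)$ defines a piecewise family over a neighborhood of $z$. We use four operations.

\emph{Composing.} A holomorphic map defined near the closure of the values can be applied to one or several piecewise families, after intersecting the covers and shrinking the $D_i$.

\emph{Adding parameters.} When the system of parameters is enlarged, we regard $f$ as independent of the new coordinates.

\emph{Moving parameters.} If the $s_a$ are changed by a uniformly small amount, the same $f_i$ still define a piecewise family. Indeed, for some $\delta>0$ every $D_i$ contains the $\delta$-neighborhood of $\tau(O_i)$, and by the identity theorem the agreement in (2) holds on the whole $\delta$-ball in $\C^{I(z)}$.

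\emph{Averaging.} Let $f^b$ be piecewise families over open sets $O^b$, and let $\{\rho_b\}$ be a finite smooth partition of unity with $O\cap\supp\rho_b\subset O^b$. Add the $\rho_b$ as parameters, with $s_b=1$. The germs
\[
f_z=\sum_{b\in I(z)}t_bf^b_z\Big/\sum_{b\in I(z)}t_b
\]
define a piecewise family over $O$, with values $\sum\rho_b(z)f^b(z)$. For the cover, refine the sets $\bigcap_{b\in E}O^b\setminus\bigcup_{b\notin E}\supp\rho_b$, where $E$ runs over sets of new indices.

\begin{definition}
A \emph{perturbation} is a piecewise family $J$ of tame structures over $\cZ$. A \emph{solution} is a pair $(u,y)$ in which $u$ is a $J(z)$-holomorphic stable map for $z=([u],y)$.

A property of the germ $J_z$ holds \emph{along} a compact set $Q\subset X$ if it holds for $J_t$ on a fixed neighborhood $U$ of $Q$, for all $t$ in a neighborhood $D$ of $\tau(z)$ in $\C^{I(z)}$. The perturbation is \emph{integrable} if $J_z$ is integrable along $K_z$ for every solution. We then call $U\times D\to D$ a \emph{local model} at the solution.
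\end{definition}

When $\Lambda$ is a point, the values of a perturbation form a curve-dependent almost complex structure. The space of solutions is compact by Gromov's theorem. By \eqref{eq:faces}, every solution $(u',y')$ close to a given one is a holomorphic map into the fiber over $\tau(z')$ of the same local model. This remains true after a small move of the parameters.

\subsection{Stable maps to complex families}\label{sec:kuranishi}
Let $\cY\to D$ be a holomorphic submersion. For a proper flat family of compact complex spaces over a base $B$, the holomorphic maps from its fibers to the fibers of $\cY$ are represented by a complex space over $B\times D$ \cite{douady,pourcin}.

Given a stable map $u$ to a fiber of $\cY$, stabilize the domain by marked points at which $u$ is an immersion. Form the mapping space for the versal family of the marked curve, and require the marked points to map to local hypersurfaces transverse to $u$. We obtain a complex space $S$ carrying a family of stable maps, which is a universal deformation of each of its members. We call $S$ a \emph{deformation space} of $u$. Its topology is that of uniform convergence on the fibers of the versal family, so a sequence that Gromov converges to $u$ is eventually represented by a convergent sequence in $S$. The degenerate members form an analytic subset. We denote its complement by $S^\circ$.

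\section{Censorship assuming regularity}

Here we define regular perturbations and show that they have the properties claimed in the introduction. Let $\Delta$ denote a small disk about $0\in\C$.

\begin{definition}
A stable map $u$ to a complex manifold is \emph{smoothable} if a neighborhood of its image is the central fiber of a holomorphic submersion $\cY'\to\Delta$, and $u$ is the central member of a holomorphic family of stable maps to the fibers of $\cY'$ whose other members are embedded.
\end{definition}

The target may deform arbitrarily, so smoothability depends only on the complex structure near the image of $u$. In particular it makes sense for solutions of an integrable perturbation. A related notion, in which the target is enlarged instead, is studied in \cite{RS}.

At an embedded solution, the linearization of \eqref{eq:main} acts on normal vector fields as a real Cauchy--Riemann operator plus an operator of finite rank. It has index $2d$, and the linear homotopy to a complex linear Cauchy--Riemann operator orients its determinant line. We say that a set of stable maps has \emph{dimension at most $e$} if it is covered by countably many smooth families of dimension at most $e$, each with domains of constant topological type.

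\begin{definition}\label{def:regular}
A perturbation is \emph{regular} if:
\begin{enumerate}
\item It is integrable.
\item At each embedded solution the linearization in $(u,y)$ is surjective, and for $y\in\partial\Lambda$ so is the linearization in $u$.
\item The degenerate smoothable solutions have dimension at most $2d+\dim\Lambda-2$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:pseudocycle}
For a regular perturbation, the embedded solutions form an oriented manifold $\cM$ of dimension $2d+\dim\Lambda$, with boundary over $\partial\Lambda$. Their degenerate limits have dimension at most $\dim\cM-2$. The map $\cM_k\to X^k$ is a pseudocycle if $\Lambda$ is a point, and a bordism between its restrictions to the two ends if $\Lambda=[0,1]$.
\end{theorem}

\begin{proof}
The first statement is the implicit function theorem. Suppose embedded solutions converge to $(u,y)$. They eventually lie in a local model at $(u,y)$, so $u$ lies in the closure of $S^\circ$ in a deformation space $S$ for this model. Since $S\setminus S^\circ$ is analytic, there is a holomorphic disk in $S$ centered at $u$ and otherwise contained in $S^\circ$. Thus $u$ is smoothable, and the second statement follows from Definition \ref{def:regular}(3).

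A sequence in $\cM_k$ with no convergent subsequence has a degenerate Gromov limit $u$, and its evaluations accumulate in the $k$-th power of the image of $u$. The limit set of the evaluation map is therefore covered by smooth images of countably many manifolds of dimension at most $\dim\cM_k-2$.
\end{proof}

A pseudocycle defines an integral homology class, which depends only on its bordism class \cite{zinger-pseudo}.

\section{Spanning families have no excess smoothable maps}\label{sec:spanning}

This section is purely complex analytic. Let $\cY\to D$ be a holomorphic submersion of relative dimension $n$, with $D\subset\C^N$ open, and let $u$ be a stable map to a fiber $Y$. Write $[u]=\sum m_i[C_i]$ with $C_i$ distinct and irreducible. Let $\widehat C\subset Y$ be the subspace defined by the ideal $\prod\mathcal I_{C_i}^{m_i}$, and put
\[
H(u)=H^1(\widehat C,TY|_{\widehat C}).
\]
This space depends on $u$ only through $[u]$.

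\begin{definition}
A set of coordinate directions in $\C^N$ \emph{spans at $u$} if the restrictions of their Kodaira--Spencer classes from $H^1(Y,TY)$ span $H(u)$. The family \emph{spans at $u$} if the set of all directions does.
\end{definition}

\begin{lemma}\label{lem:open}
Let $\varphi\colon\cS\to\cY\times_DS$ be a holomorphic family of stable maps $u_s$ over a reduced space $S$. Let $\cN$ be the subspace defined by the zeroth Fitting ideal of $\varphi_*\cO_\cS$. Then $\cN$ contains the image of $\varphi$ as a subspace, and $H^1(\cN_s,T_{\cY/D}|_{\cN_s})=H(u_s)$. Moreover, the condition that a given set of directions spans at $u_s$ is open in $s$.
\end{lemma}

\begin{proof}
The Fitting ideal is contained in the annihilator and has the same zero set. This gives the first claim, and shows that $\pi\colon\cN\to S$ is proper with one-dimensional fibers.

Over a neighborhood of a general point of a component $C_i$ of the image of $u_s$, the map $\varphi$ is finite, so $\varphi_*\cO_\cS$ commutes with restriction to the fiber. There $u_s$ is a trivial $m_i$-sheeted cover, and the restriction is $\cO_{C_i}^{\oplus m_i}$, with Fitting ideal $\mathcal I_{C_i}^{m_i}$. So $\cN_s$ and $\widehat C$ agree outside a finite set. Restriction from either to $\cN_s\cap\widehat C$ is surjective with finitely supported kernel, hence is an isomorphism on $H^1$.

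By Grauert's theorem $R^1\pi_*(T_{\cY/D}|_\cN)$ is coherent. As $R^2\pi_*$ vanishes on coherent sheaves, $R^1\pi_*$ is right exact, so the fiber of this sheaf at $s$ is $H(u_s)$. The Kodaira--Spencer classes of the coordinate vector fields are sections of it. Openness follows from Nakayama's lemma.
\end{proof}

By Section \ref{sec:kuranishi}, spanning is therefore open in the Gromov topology.

\begin{lemma}\label{lem:lift}
Let $\cC\to\Delta$ be proper and flat, and let $f_0\colon\cC_0\to Y=\cY_{t_0}$ be holomorphic. Suppose that the Kodaira--Spencer map $T_{t_0}D\to H^1(\cC_0,f_0^*TY)$ is surjective. Then, after shrinking $\Delta$, the map $f_0$ extends to a holomorphic map $f\colon\cC\to\cY$ covering some map $\Delta\to D$.
\end{lemma}

\begin{proof}
Consider the mapping space over $\Delta\times D$. It suffices to show that its projection to $\Delta$ is smooth at $f_0$, and we check the infinitesimal lifting criterion. Let $R'\to R$ be a surjection of Artin local $\cO_{\Delta,0}$-algebras with one-dimensional kernel. Suppose given an $R$-point $t$ of $D$ and a map $\cC_R\to\cY$ over it extending $f_0$.

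Lift $t$ arbitrarily to $R'$. Since $\cY\to D$ is a submersion, the map lifts locally to $\cC_{R'}$. By flatness the local lifts form a torsor under $f_0^*TY$, which has a class in $H^1(\cC_0,f_0^*TY)$. Changing the lift of $t$ by a tangent vector changes this class by the Kodaira--Spencer class of that vector. So the class vanishes for a suitable lift of $t$.
\end{proof}

\begin{proposition}\label{prop:no excess}
Let $S$ be a deformation space such that $\cY\to D$ spans at every member of $S$. Then $S^\circ$ is smooth of complex dimension $d+\dim D$, and every smoothable member lies in $\overline{S^\circ}$. Thus the degenerate smoothable members lie in an analytic set of complex dimension at most $d+\dim D-1$.
\end{proposition}

\begin{proof}
For an embedded curve $C$ with normal bundle $N_C$, the map $H(u)=H^1(C,TY|_C)\to H^1(C,N_C)$ is surjective. So the linearized equation, including the directions of $D$, is surjective, and $S^\circ$ is smooth of dimension $\chi(N_C)+\dim D=d+\dim D$.

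Let $u$ be a smoothable member, and let $\varphi\colon\cS\to\cY'$ be a smoothing over $\Delta$. Let $\cC\subset\cY'$ be its image. Then $\cO_\cC\subset\varphi_*\cO_\cS$ has no torsion over $\Delta$, so $\cC$ is flat. Away from $0$, the map $\cS\to\cC$ is an isomorphism. By Lemma \ref{lem:open} we have $\cC_0\subset\cN_0$, so $H(u)$ surjects onto $H^1(\cC_0,TY|_{\cC_0})$.

Lemma \ref{lem:lift} now extends the inclusion $\cC_0\subset Y$ to a map $f\colon\cC\to\cY$. It is a closed embedding on the central fiber, hence on nearby fibers. Thus $f\circ\varphi$ deforms $u$ to embedded curves inside the given family $\cY$, and $u\in\overline{S^\circ}$. Finally, $\overline{S^\circ}$ is a union of irreducible components of $S$, in which $\overline{S^\circ}\setminus S^\circ$ is analytic and nowhere dense.
\end{proof}

\begin{remark}
In this proof $\chi(\cO_{\cC_0})=1-g$. If all $m_i=1$, then $\cC_0$ differs from the reduced image of $u$ only by embedded points, so that image has arithmetic genus at least $g$. For integrable perturbations this is a quantitative counterpart of Theorem \ref{thm:ES}: the genus absorbed by ghosts must reappear in the singularities of the image.
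\end{remark}

\section{Holomorphic coordinates at small scales}

In this section we construct holomorphic coordinates near pieces of a curve, with bounds independent of the curve. The \emph{chart at $x$ of scale $r$} is the map $v\mapsto\exp_x(rv)$, and $B_R$ is the ball of radius $R$ in this chart.

\subsection{Monotonicity}
For a $J$-holomorphic map, let $a(x,R)$ be its area in the ball of radius $R$ about $x$. Here both ball and area are measured in normal coordinates, with the constant metric obtained by averaging the given one over $J(x)$.

\begin{lemma}\label{lem:monotonicity}
Let $\mathcal J$ be a set of smooth structures that is bounded in $C^{1/2}$ and uniformly tame.
\begin{enumerate}
\item There are $c,R_0>0$ such that for every $J\in\mathcal J$ and every $J$-holomorphic stable map, $e^{c\sqrt R}a(x,R)/\pi R^2$ is nondecreasing for $R\le R_0$. It is uniformly bounded, and is at least $1$ if $x$ lies on the curve.
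\item Let $u_\alpha$ be holomorphic for $J_\alpha\in\mathcal J$, and suppose $x_\alpha\to x$, $J_\alpha(x_\alpha)\to j$ and $r_\alpha\to0$. In the charts at $x_\alpha$ of scale $r_\alpha$, a subsequence converges to a holomorphic $1$-chain in $(T_xX,j)$. The currents and area measures converge, and the supports converge locally in the Hausdorff sense.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega_0$ be the K\"ahler form of the constant metric. In the ball of radius $R$, its value on a $J$-complex line is at least $(1-\frac c4\sqrt R)$ times the area form, for a uniform $c$. Stokes' theorem for the radial primitive and the coarea formula give, for almost all $R$,
\[
(1-\tfrac c4\sqrt R)\,a(x,R)\le\tfrac R2\,\partial_Ra(x,R).
\]
This integrates to the monotonicity. The upper bound follows because $\omega(A)$ bounds the total area. The lower bound holds at immersed points, and these are dense.

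In (2), the rescaled currents are closed, integral and of locally bounded mass. A subsequence converges to a closed integral current by the Federer--Fleming theorem. The rescaled structures converge locally uniformly to $j$, so the limit is positive of bidimension $(1,1)$. It is a holomorphic chain by King's theorem \cite{king}. Area is computed by $\omega_0$ up to a factor tending to $1$, so area measures converge. The lower bound in (1) then gives convergence of supports.
\end{proof}

\subsection{Coordinates}\label{sec:coordinates}
Fix a perturbation $J^0$, with coefficient $\mu^0$. For small $r$, let $Z_r\subset\cZ$ be the closure of the set of $([u],y)$ for which $u$ is a stable map that is holomorphic for some smooth $J'$ with
\begin{equation}\label{eq:Zr}
\|J'-J^0([u],y)\|_{C^{1/2}}\le r^{1/4}.
\end{equation}
The masses are bounded, so $Z_r$ is compact and metrizable. The measures $f\mapsto T(f\omega)$ depend continuously on $T$ and are uniformly comparable to mass. Hence the lower bound in Lemma \ref{lem:monotonicity} shows that $z\mapsto K_z$ is Hausdorff continuous on $Z_r$.

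Let $\|\cdot\|_r$ be the supremum, over all charts of scale $r$, of the $C^{3,1/2}$ norm on $B_6$. Let $P^\delta$ denote the closed $\delta r$-neighborhood of a set $P\subset X$. In the chart at $x$ we have the piecewise family over $\cZ$ of real linear isomorphisms
\[
L=\pi'-\mu^0(x)\pi''\colon T_xX\to T'_x\cong\C^n,
\]
where $\pi',\pi''$ are the projections to $T',T''$. The structure $L(z)^*i$ is constant in the chart and equals $J^0(z)$ at $x$. So on $B_6$ it differs from $J^0(z)$ by $\cO(r)$ in $C^{3,1/2}$, uniformly in $x$ and $z$.

\begin{lemma}\label{lem:coordinates}
Given $\delta\in(0,1]$ and $M$, there are $\delta'\in(0,\delta)$ and $M'$ such that the following holds for all small $r$, in every chart of scale $r$. Let $z\in Z_r$, let $P\subset K_z\cap\overline B_4$ be compact, and let $J$ be integrable near $P^\delta$ with $\|J-J^0(z)\|_r\le Mr$. Then there are an open set $W$, Stein for $J$, with $P^{\delta'}\subset W\subset P^\delta$, and a smooth map $F\colon B_6\to\C^n$ which is $J$-holomorphic on $W$ and satisfies
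\[
\|F-L(z)\|_{C^{4,1/2}}\le M'r.
\]
\end{lemma}

\begin{proof}
Otherwise there are $r_\alpha\to0$ and data $x_\alpha,z_\alpha,P_\alpha,J_\alpha$ for which the conclusion fails with $\delta'=1/\alpha$ and $M'=\alpha$. In particular $P_\alpha\ne\emptyset$. Passing to a subsequence, we may assume that in the charts $J_\alpha$ converges in $C^{3,1/2}$ to a constant structure $j$, and $P_\alpha$ converges to a compact set $P$.

Choose stable maps $u_\alpha$ as in \eqref{eq:Zr} which approximate $z_\alpha$ so well that the supports, and the values of $J^0$, differ by at most $r_\alpha^2$. The structures for which they are holomorphic tend to $j$ at $x_\alpha$. By Lemma \ref{lem:monotonicity}, $P$ lies on an analytic curve $V$ in $(T_xX,j)$.

The part of $V$ in the open $\delta/2$-neighborhood of $P$ is one-dimensional and has no compact component, so it is Stein. By Siu's theorem \cite{siu}, a Stein subvariety of a complex manifold has arbitrarily small Stein neighborhoods. Take one, $\Omega$, inside the $\delta/2$-neighborhood of $P$. Choose a smooth strictly plurisubharmonic exhaustion $\phi$ of $\Omega$ which is negative on $P$, and put $W_i=\{\phi<i\}$. For large $\alpha$ we have $P_\alpha^{1/\alpha}\subset W_0$ and $\overline W_2\subset P_\alpha^\delta$, and $\phi$ is uniformly strictly $J_\alpha$-plurisubharmonic on $\overline W_2$. In particular $W_0$ and $W_2$ are Stein for $J_\alpha$.

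Apply H\"ormander's estimate \cite[VIII.6]{demailly} on $(W_2,J_\alpha)$, with K\"ahler form $i\partial\bar\partial\phi$. As weight take a fixed multiple of $\phi$ that dominates the curvature of the anticanonical bundle; this bundle has metrics of uniformly bounded curvature since $J_\alpha$ is bounded in $C^3$. We obtain solutions of
\[
\bar\partial_{J_\alpha}v_\alpha=-\bar\partial_{J_\alpha}L(z_\alpha)
\]
with an $L^2$ bound independent of $\alpha$. The right side is $\cO(r_\alpha)$ in $C^{3,1/2}$. Interior Schauder estimates give $v_\alpha=\cO(r_\alpha)$ in $C^{4,1/2}$ near $\overline W_1$. Let $\psi$ be a fixed cutoff function, equal to $1$ on $W_0$ and supported in $W_1$. Then $W=W_0$ and $F=L(z_\alpha)+\psi v_\alpha$ satisfy the conclusion for large $\alpha$, a contradiction.
\end{proof}

We will also need to extend coordinates holomorphically in the parameters. No estimate is required for this.

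\begin{lemma}\label{lem:extend}
Let $J_t$, $t\in D$, be a holomorphic family that is integrable on $U$, and let $D'$ be the intersection of $D$ with an affine subspace through $t_0$. Let $V\subset U$ be a locally closed Stein subvariety for $J_{t_0}$, and let $Q\subset V$ be compact. Let $F_t\colon G\to\C^n$, $t\in D$, be a holomorphic family of smooth maps on an open set $G\supset V$, which are $J_t$-holomorphic on a fixed neighborhood of $V$ when $t\in D'$.

Then for $t$ near $t_0$ there is a holomorphic family $\widetilde F_t\colon G\to\C^n$ which equals $F_t$ for $t\in D'$ and is $J_t$-holomorphic on a fixed neighborhood of $Q$.
\end{lemma}

\begin{proof}
By Siu's theorem, $V\times\{t_0\}$ has a Stein neighborhood $\Omega$ in $U\times D$ so small that $F$ is holomorphic on the closed submanifold $\Omega\cap(U\times D')$. By Cartan's Theorem B this restriction extends to a holomorphic map $F'$ on $\Omega$. Choose a cutoff function $\psi$ on $G$, equal to $1$ near $Q$, with $\supp\psi\times\{t_0\}$ compact in $\Omega$. Put $\widetilde F=F+\psi(F'-F)$.
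\end{proof}

\section{Perturbations ensuring integrability}

We say that two perturbations \emph{agree over $\partial\Lambda$} if they have the same solutions there and if, for each such solution $z$, their values coincide on a fixed neighborhood of $K_z$ at all nearby points over $\partial\Lambda$. They then have the same linearizations in $u$, and the same smoothable solutions, over $\partial\Lambda$.

\begin{proposition}\label{prop:integrable}
Let $J^0$ be a perturbation such that $J^0_z$ is integrable along $K_z$ for all solutions over $\partial\Lambda$. For every $\epsilon>0$ there is an integrable perturbation $J$ which agrees with $J^0$ over $\partial\Lambda$ and satisfies $\|J(z)-J^0(z)\|_{C^{1/2}}<\epsilon$ for all $z$.
\end{proposition}

\begin{proof}
Choose a maximal $r$-separated set of \emph{centers} in $X$. Divide them into $m$ colors, with $m$ independent of $r$, so that centers of the same color are more than $6r$ apart. Let $X_j$ be the union of the closed $r$-balls about the centers of color at most $j$. Thus $X_0=\emptyset$ and $X_m=X$. Put $X_j(z)=X$ if $z$ lies over $\partial\Lambda$, and $X_j(z)=X_j$ otherwise.

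We find constants $M_j$ and $\delta_j\in(0,1]$, independent of $r$, and for all small $r$ perturbations $J^j$, such that:
\begin{enumerate}
\item[(a)] $\|J^j(z)-J^0(z)\|_r\le M_jr$ for all $z\in\cZ$;
\item[(b)] for $z\in Z_r$, the germ $J^j_z$ is integrable along $(K_z\cap X_j(z))^{\delta_j}$;
\item[(c)] for $z\in Z_r$ over $\partial\Lambda$, we have $J^j_z=J^0_z$ along $K_z^{\delta_j}$.
\end{enumerate}

For $j=0$ take $\delta_0=1$. Only (b) over $\partial\Lambda$ needs proof. Gromov compactness holds for uniformly convergent almost complex structures \cite{IS}. So as $r\to0$, any sequence of points of $Z_r$ subconverges, together with its supports, to a solution of $J^0$. Over $\partial\Lambda$ that solution has a local model, and (b) follows for small $r$.

Suppose $J^j$ has been constructed. Let $\delta',M'$ be the constants that Lemma \ref{lem:coordinates} provides for $\delta_j,M_j$. For $z\in Z_r$ and a center $x$ of color $j+1$, work in the chart at $x$ and put
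\[
P_z=K_z\cap X_j(z)\cap\overline B_4.
\]
Apply Lemma \ref{lem:coordinates} to $P_z$ and $J^j(z)$. Then apply Lemma \ref{lem:extend} with $V=W$, $Q=P_z^{\delta'}$ and $D'=\{\tau(z)\}$. We obtain a germ $F^z$ on $\C^{I(z)}$ of maps $B_6\to\C^n$, which is $J^j_z$-holomorphic along $P_z^{\delta'}$.

The set $P_z$ is upper semicontinuous in $z\in Z_r$. Hence $z$ has a neighborhood $O^z$ in $\cZ$ over which $F^z$ defines a piecewise family satisfying
\begin{align}
&\|F^z(z')-L(z')\|_{C^{4,1/2}(B_5)}\le2M'r&&\text{for }z'\in O^z,\label{eq:close}\\
&F^z_{z'}\text{ is $J^j_{z'}$-holomorphic along }P_{z'}^{\delta'}&&\text{for }z'\in O^z\cap Z_r.\label{eq:hol}
\end{align}
We may use the same $O^z$ for all centers of color $j+1$. Take a partition of unity adapted to these neighborhoods of the points of $Z_r$. Average the families $F^z$, using $L$ for the term $\rho_0$. Both properties are preserved by averaging, and $\rho_0$ vanishes near $Z_r$. So for each center we obtain a piecewise family $F$ over $\cZ$ which satisfies \eqref{eq:close} on $\cZ$ and \eqref{eq:hol} on $Z_r$.

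Fix a cutoff function $\chi$, equal to $1$ near $\overline B_2$ and supported in $B_3$. In each of the disjoint balls $B_3$ of color $j+1$, set
\[
\mu^{j+1}=\mu^j+\chi\cdot(\mu(F)-\mu^j),
\]
and set $\mu^{j+1}=\mu^j$ elsewhere. By \eqref{eq:close}, $\mu(F(z))$ is within $\cO(r)$ of $\mu(L(z))$, and hence of $\mu^0(z)$. This gives (a) with a constant independent of $r$, and it gives tameness for small $r$.

Let $z\in Z_r$. A point of $(K_z\cap X_j(z))^{\delta'}$ in $\supp\chi$ lies in $P_z^{\delta'}$, along which $\mu(F)=\mu^j$ by \eqref{eq:hol}. Therefore $J^{j+1}_z=J^j_z$ along $(K_z\cap X_j(z))^{\delta'}$. Near each $\overline B_2$ the new structure is $F^*i$, which is integrable. This proves (b) and (c) with $\delta_{j+1}=\delta'$.

Take $J=J^m$. By (a), $J(z)-J^0(z)$ is $\cO(r)$ in $C^0$ and $\cO(1)$ in $C^1$, so it is $\cO(r^{1/2})$ in $C^{1/2}$. For small $r$ this is less than both $\epsilon$ and $r^{1/4}$. By \eqref{eq:Zr}, every solution of $J$ then lies in $Z_r$, and (b) shows that $J$ is integrable. The solutions of $J^0$ also lie in $Z_r$, so (c) gives agreement over $\partial\Lambda$.
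\end{proof}

\section{Perturbations ensuring regularity}\label{sec:regularity}

We first add enough parameters for Section \ref{sec:spanning} to apply, and then move the parameters generically.

\subsection{Regluing}

\begin{proposition}\label{prop:span}
Let $J$ be an integrable perturbation. There is an integrable perturbation with more parameters and the same values, such that the directions $I^\circ(z)$ span at every solution.
\end{proposition}

\begin{proof}
\emph{Step 1: one solution.} Fix a solution $(u,y)$, with corresponding point $z\in\cZ$, image $K$, and local model $U\times D$. Choose a smooth point $p_i$ of $K$ on each irreducible component. After shrinking $D$, there are a disjoint union $G$ of neighborhoods of the $p_i$ and holomorphic fiber coordinates
\[
F_t=(x,w)\colon G\to\C\times\C^{n-1},\qquad t\in D,
\]
such that at $t=\tau(z)$ each $p_i$ has coordinates $(0,0)$ and $K\cap G=\{w=0\}$.

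The equation $x=0$ defines a Cartier divisor $E$ on $\widehat C$. It meets every component, so it is ample, and $H^1(\widehat C,TX(qE))=0$ for large $q$. Hence $H(u)$ is spanned by the coboundaries of finitely many principal parts $h_1,\dots,h_e$ along $E$. We take each $h_l$ to be a vector field $x^{-i}w^\beta\partial_j$ on one component of $G$, and zero on the others.

Choose $\psi\in C_c^\infty(G)$ equal to $1$ near the $p_i$. Choose $\chi\in C_c^\infty(G\setminus\{x=0\})$ equal to $1$ near $K\cap\supp d\psi$. For small $\theta\in\C^e$ and maps $F$ close to $F_{\tau(z)}$, define
\[
\mathcal R(\mu,F,\theta)=\mu+\chi\cdot\bigl(\mu(F^\theta)-\mu(F)\bigr),\qquad F^\theta=F+\psi\sum_l\theta_l\,h_l\circ F.
\]
This is holomorphic in all three arguments, and equals $\mu$ at $\theta=0$. It has the following property.

\begin{itemize}
\item[$(*)$] Let $K'$ be a compact set such that $\chi=1$ near $K'\cap\supp d\psi$. If $\mu$ is integrable near $K'$ and $F$ is $\mu$-holomorphic near $K'\cap\supp\chi$, then $\mathcal R(\mu,F,\theta)$ is integrable on a neighborhood of $K'$ independent of $\theta$.
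\end{itemize}

Indeed, off $\supp d\psi$ the map $F^\theta$ is locally a holomorphic function of $F$, so $\mathcal R=\mu$. Near $K'\cap\supp d\psi$ we have $\chi=1$ and $\mu=\mu(F)$, so $\mathcal R=\mu(F^\theta)$.

By $(*)$, the structures $\mathcal R(\mu_t,F_t,\theta)$ form a complex family near $K$. At $(\tau(z),0)$ the Kodaira--Spencer class of $\theta_l$ is represented, up to sign, by $\bar\partial\psi\otimes h_l$. This is the coboundary of $h_l$. Thus the directions $\theta$ span at $u$, and at every other stable map with the same current.

By Lemma \ref{lem:open} and compactness of the space of solutions, $z$ has a neighborhood $O$ with the following property. For every solution with $z'\in O$, the directions $\theta$ span at it, over the point $(\tau(z'),0)$, and $\chi=1$ near $K_{z'}\cap\supp d\psi$. We may assume that $F$ defines a piecewise family over $O$. Choose a smooth function $\rho\colon\cZ\to[0,1]$ supported in $O$, with $\rho(z)>0$.

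\emph{Step 2: all solutions.} Choose finitely many sets of such data, indexed by $b=1,\dots,m$, so that the sets $\{\rho_b>0\}$ contain all solutions. Their supports in $X$ may overlap, so we perform the regluings one after another. At stage $b$ we add the components of $\theta^b$ as parameters, each with $\rho=\rho_b$ and $s=0$, together with some averaging parameters. We construct integrable perturbations $J^b$, starting from $J$, such that:
\begin{enumerate}
\item[(i)] where all the $\theta$'s vanish, the germs of $J^b$ are those of $J$;
\item[(ii)] for $b'\le b$ and $z\in\supp\rho_{b'}$, where all the $\theta$'s other than $\theta^{b'}$ vanish, the germ $J^b_z$ is $\mathcal R_{b'}(\mu,F^{b'},\theta^{b'})$.
\end{enumerate}
The $\theta$-components of $\tau$ are zero, so by (i) the values and the solutions never change.

Suppose $J^{b-1}$ is given, and consider a solution with $z\in\supp\rho_b$. The curve $K_z\cap G_b$ lies in holomorphic coordinate charts, so it has no compact component and is Stein. Apply Lemma \ref{lem:extend} to $J^{b-1}_z$ and $F^b$, with
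\[
V=K_z\cap G_b,\qquad Q=K_z\cap\supp\chi_b,\qquad D'=\{\theta^1=\dots=\theta^{b-1}=0\}.
\]
The resulting germ is $J^{b-1}$-holomorphic along $K_{z'}\cap\supp\chi_b$ for all solutions with $z'$ near $z$. Average these germs using a partition adapted to the compact set of solutions in $\supp\rho_b$, with $F^b$ itself for the term $\rho_0$. We get a piecewise family $\widetilde F^b$ over $O^b$. It equals $F^b$ where the earlier $\theta$'s vanish, and it is $J^{b-1}_z$-holomorphic along $K_z\cap\supp\chi_b$ for every solution in $\supp\rho_b$.

Define $J^b$ to be $\mathcal R_b(\mu^{b-1},\widetilde F^b,\theta^b)$ over $O^b$, and $J^{b-1}$ off $\supp\rho_b$. On the overlap $\theta^b$ vanishes on $\C^{I(z)}$, so the germs agree. By $(*)$ the perturbation $J^b$ is integrable, and (i) and (ii) hold by construction.

Finally, every solution has $\rho_b(z)>0$ for some $b$. The directions $\theta^b$ then belong to $I^\circ(z)$, and they span for $J^m$ by (ii).
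\end{proof}

\subsection{Generic parameters}

\begin{theorem}\label{thm:regular}
Let $J^0$ be a perturbation whose solutions over $\partial\Lambda$ satisfy the conditions of Definition \ref{def:regular}. For every $\epsilon>0$ there is a regular perturbation which agrees with $J^0$ over $\partial\Lambda$ and whose values are within $\epsilon$ of those of $J^0$ in $C^{1/2}$.
\end{theorem}

\begin{proof}
Apply Propositions \ref{prop:integrable} and \ref{prop:span}, and call the result $J$. Put $\beta=1$ if $\Lambda$ is a point, and $\beta(y)=y(1-y)$ otherwise. For small $c\in\C^N$, let $J_c$ be obtained by moving $s_a$ to $s_a+\beta c_a$, and let $\tau_c$ be the new parameter map. Nothing changes over $\partial\Lambda$. We show that $J_c$ is regular over the interior of $\Lambda$ for almost all small $c$.

As $c\to0$, solutions of $J_c$ subconverge to solutions of $J$. So for small $c$ they all lie in finitely many fixed local models of $J$, and $J_c$ is integrable. By \eqref{eq:faces} and Lemma \ref{lem:open}, the directions $I^\circ(z)$ still span at every solution.

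For each of these models $U\times D$ and each subset $I$ of its coordinates, restrict the model to $D\cap\C^I$. Cover the stable maps at which the restricted family spans by countably many deformation spaces $S_I$ as in Proposition \ref{prop:no excess}. Divide each $\overline{S_I^\circ}\setminus S_I^\circ$ into countably many complex manifolds over which the topological type of the domain is constant. These have complex dimension at most $d+|I|-1$.

Let $\Sigma$ be one of these manifolds, or $S_I^\circ$ itself. Periods are smooth functions on $\Sigma$. On the open subset of $\Sigma\times\operatorname{int}\Lambda$ where $\rho_a>0$ for all $a\in I$, consider the smooth map to $\C^I$ with components
\[
\Phi_a=\frac1\beta\Bigl(\frac{t_a}{\rho_a}-s_a\Bigr).
\]
These maps do not depend on $c$. By Sard's theorem, for almost every $c$ the projection $c_I$ is a regular value of all of them. Fix such a $c$.

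Let $(u,y)$ be a solution of $J_c$ with $y\in\operatorname{int}\Lambda$, and put $I=I^\circ(z)$. Since $\tau_c(z)\in\C^I$ and the directions $I$ span, $u$ is a member of some $S_I$. The equation $t=\tau_c(z)$ says that $\Phi=c_I$. If $u$ is degenerate and smoothable, then $u\in\overline{S_I^\circ}\setminus S_I^\circ$ by Proposition \ref{prop:no excess}. So $(u,y)$ lies in one of countably many manifolds $\Phi^{-1}(c_I)$ of real dimension at most
\[
2(d+|I|-1)+\dim\Lambda-2|I|=2d+\dim\Lambda-2.
\]

Suppose instead that $u$ is embedded. Let $S^\circ$ be the manifold of nearby curves in the unrestricted local model. The nearby solutions are the zeros of $t-\tau_c$ on $S^\circ\times\Lambda$. As $S^\circ$ is transversely cut out, it suffices to show that this map is a submersion at $(u,y)$. For $a\notin I$ the function $\rho_a$ attains its minimum $0$ at $z$, so the corresponding component has differential $dt_a$. These differentials are independent, with common kernel $T(S_I^\circ\times\Lambda)$, because $S_I^\circ$ is transversely cut out too. On that kernel the components with $a\in I$ have differentials $\beta\rho_a\,d\Phi_a$, which are jointly surjective by the choice of $c$.
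\end{proof}

Taking $\Lambda$ to be a point and $J^0=J_0$ constant, Theorems \ref{thm:regular} and \ref{thm:pseudocycle} give Theorem \ref{thm:censorship}. The next result completes the proof of Theorem \ref{thm:invariant intro}.

\begin{theorem}\label{thm:invariance}
The class of $\cM_k\to X^k$ is the same for all regular perturbations, and is constant along paths of symplectic forms.
\end{theorem}

\begin{proof}
Given two regular perturbations, take the union of their parameters and regard both as perturbations over $\Lambda=[0,1]$. Average them with a partition of unity that depends only on $y$, and is $(1,0)$ near $y=0$ and $(0,1)$ near $y=1$. Theorem \ref{thm:regular} applies to the result, and Theorem \ref{thm:pseudocycle} gives a bordism between the two pseudocycles.

The values of a perturbation lie in a compact set of tame structures. After shrinking the sets $D_i$, it is therefore also a perturbation for all forms near $\omega$. Neither regularity nor the oriented pseudocycle refers to $\omega$. So the class is locally constant in $\omega$.
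\end{proof}

\section{Comparison with classical counts}\label{sec:comparison}

In this section we prove Theorem \ref{thm:comparison}. Our perturbations are small only in a H\"older norm, so we need a form of ghost bubble censorship that holds for H\"older convergence. Let $\gamma$ be a smooth map to $X^k$ from a closed oriented manifold of dimension $2nk-2d-2k$. A stable map \emph{meets $\gamma$} if the $k$-th power of its image intersects the image of $\gamma$.

\begin{proposition}\label{prop:classical}
Let $J_0$ be tame. Suppose that the current of every $J_0$-holomorphic stable map meeting $\gamma$ is a smooth embedded curve, of any genus, with multiplicity one. Suppose also that the embedded genus $g$ curves constrained by $\gamma$ are transversely cut out. Then they are finite in number, and their signed count is $\Emb_{g,A,k}\cdot[\gamma]$.
\end{proposition}

\begin{proof}
Let $u_\alpha$ be embedded curves, holomorphic for smooth structures converging to $J_0$ in $C^{1/2}$, and meeting maps that converge to $\gamma$. We claim that any Gromov limit $u$ is embedded. By hypothesis $[u]=[C]$ for a smooth curve $C$. If $u$ is degenerate, it has a ghost attached at a single point, and this ghost has positive genus by stability. The image $C_\alpha$ of $u_\alpha$ then contains a subsurface of positive genus whose diameter tends to zero.

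At a small fixed radius, the monotone quantity of Lemma \ref{lem:monotonicity} is close to $1$ at all points of $C$, hence at all points of $C_\alpha$ for large $\alpha$. So any rescaled limit centered at points of the $C_\alpha$ passes through the origin and has area at most $\pi R^2$ in every centered ball of radius $R$. Such an analytic curve is a line. It follows that for each $\eta>0$ there is $R_1$ such that, for large $\alpha$, the curve $C_\alpha$ is within Hausdorff distance $\eta R$ of a $2$-plane in every ball of radius $R\le R_1$ centered on it. For small $\eta$, Reifenberg's theorem \cite{reifenberg} then says that the part of $C_\alpha$ in any ball of a definite radius lies in a topological disk. This contradiction proves the claim.

Now consider a path of curve-dependent structures within $\epsilon$ of $J_0$ in $C^{1/2}$, and a path of constraints within $\epsilon$ of $\gamma$. For small $\epsilon$ the constrained embedded solutions form a compact space. Otherwise, letting $\epsilon\to0$, we would find degenerate limits of embedded solutions which converge to a stable map $u$. By the claim and a diagonal argument $u$ is embedded. The convergence is then $C^1$ by elliptic regularity, and this is impossible for degenerate maps.

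Take a regular perturbation close to $J_0$, and a map close to $\gamma$ which is transverse to its pseudocycle. Join them to $(J_0,\gamma)$ by a path. The curves are embedded, so a generic small curve-independent change over the interior of the path achieves transversality. The constrained embedded solutions then form a compact oriented cobordism between the two counts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
A multiple of any homology class is represented by a manifold, so we may take $\gamma$ to be a generic product of maps from closed manifolds.

(1) For generic compatible $J_0$, simple curves are transversely cut out and so have $c_1\ge0$. Those that are not embedded have codimension at least two. Connected configurations of $l$ distinct simple curves, of classes $A_i$, have dimension at most $2\sum c_1(A_i)-2(l-1)$; see \cite{DW}. If $A=\sum m_iA_i$, meeting $\gamma$ has codimension $2\sum m_ic_1(A_i)$. So a configuration meeting $\gamma$ is a single embedded curve with $(m_1-1)c_1(A_1)=0$. Under either hypothesis $m_1=1$, and Proposition \ref{prop:classical} applies. The resulting count is the Gopakumar--Vafa invariant by \cite[Theorem 1.5 and footnote 11]{zinger-comparison}.

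(2) For generic $J_0$, the only stable maps that meet $\gamma$ are simple spheres with smooth domain, and their count is the Gromov--Witten invariant \cite[Sections 6.6 and 7.1]{MS}. For $n\ge3$ the simple spheres that are not embedded have codimension at least two \cite{OZ}, so they miss $\gamma$. Apply Proposition \ref{prop:classical}.

(3) We show that the standard structure, with no parameters, is regular. Embedded elliptic curves are unobstructed by the Euler sequence. Let $u$ be smoothable, with smoothing $\varphi\colon\cS\to\cY'$, and let $\cS\to\cC\to\cY'$ be the Stein factorization. Then $\cC$ is flat over $\Delta$. The structure sheaf of $\cC_0$ injects into the direct image of $\cO_{\cS_0}$, so $\cC_0$ is reduced. It is also connected, of arithmetic genus one, and has a finite map $f_0$ to $\PP^n$.

A nonzero map $f_0^*\cO(1)\to\omega_{\cC_0}$ would be generically nonzero on some component. Since $f_0$ is not constant there, we would get $h^0(\omega_{\cC_0})\ge2$, which is false. So $H^1(f_0^*\cO(1))=0$ by duality, and hence $H^1(f_0^*T\PP^n)=0$. By Lemma \ref{lem:lift}, $u$ is a limit of maps from smooth curves to $\PP^n$. These maps form an irreducible space of dimension $d$, in which embeddings are dense because $n\ge3$ and $\deg A\ge3$. The degenerate smoothable maps thus have complex dimension at most $d-1$. The moduli space carries its complex orientation, so every curve counts positively.

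(4) Here $d=0$. For any stable map $u$, the space $\widehat C$ is a thickening of one of the rational curves. The sheaf $TX|_{\widehat C}$ has a filtration whose quotients are sums of bundles $\cO(j)\otimes(\cO(2)\oplus\cO(-1)^{\oplus2})$ with $j\ge0$. Hence $H(u)=0$. By Proposition \ref{prop:no excess}, with $D$ a point, no degenerate map is smoothable and the given complex structure is regular. Its embedded solutions are the $N$ curves if $(g,m)=(0,1)$, and there are none otherwise.
\end{proof}

\end{document}
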